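\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\shd}{\mathscr{D}}
\newcommand{\sho}{\mathscr{O}}
\newcommand{\shm}{\mathscr{M}}
\newcommand{\shn}{\mathscr{N}}
\newcommand{\shl}{\mathscr{L}}
\newcommand{\shf}{\mathscr{F}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\DXS}{\shd_{X\times S/S}}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\pDR}{{}^\mathrm{p}DR}
\let\leq\leqslant
\let\geq\geqslant
\let\setminus\smallsetminus

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
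\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The fibres of the de Rham functor]{Deformation of holonomic $\shd$-modules to regular ones and the fibres of the de Rham functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every holonomic $\shd$-module on a smooth complex quasi-projective variety can be deformed to a regular one, in a flat relative holonomic family whose members all have the same de Rham complex. The ordinary de Rham functor therefore classifies all holonomic modules, regular or not, up to isomonodromic deformation. On a projective variety, it induces a bijection between deformation classes of holonomic modules and deformation classes of perverse sheaves. The proof combines a twisted Radon transform with a uniform estimate for connections whose irregular values are scaled down to zero.
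\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction.}
Let $X$ be a smooth complex quasi-projective variety and let $\pDR$ be the de Rham functor, normalized so that it sends holonomic algebraic $\shd_X$-modules to perverse sheaves. If $M$ is holonomic, we write $M_\reg$ for the regular holonomic module which has the same de Rham complex as $M$.

By the Riemann--Hilbert correspondence of Kashiwara and Mebkhout, a regular holonomic module is determined by its de Rham complex. For irregular modules this fails, and two remedies are known. Kashiwara and Kawai \cite{KK} enlarged the ring of operators: $M$ and $M_\reg$ become isomorphic over differential operators of infinite order. D'Agnolo and Kashiwara \cite{DK} enlarged the target of the functor, so that it records the Stokes phenomenon. Neither result says whether two modules with the same de Rham complex are related by deformation.

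The language for this question is that of relative holonomic modules, introduced by Monteiro Fernandes and Sabbah in \cite{MS1,MS2}. These are the coherent $\DXS$-modules with characteristic variety in $\Lambda\times S$, for a conic Lagrangian $\Lambda\subset T^*X$. They are called strict when they are flat over the parameter space $S$. Fiorot and Monteiro Fernandes \cite{FM} proved that the relative de Rham functor is $t$-exact, without any regularity assumption. With Sabbah they then proved that it is an equivalence on regular objects \cite{FMS1,FMS2}. Thus a deformation of a holonomic module always gives a deformation of its perverse sheaf, and the converse holds for regular modules.

Our main result, Theorem~\ref{T:main}, is that \emph{every holonomic module $M$ is joined to $M_\reg$ by a strict relative holonomic family whose fibres all have de Rham complex $\pDR(M)$}. No assumption is made on the dimension, the support or the singularities of $M$. In Theorem~\ref{T:class} we deduce a form of the Riemann--Hilbert correspondence for all holonomic modules which uses only the classical functor: perverse sheaves classify holonomic modules up to isomonodromic deformation. We also show there that, if $X$ is projective, holonomic modules and perverse sheaves have the same deformation classes. Consequently any deformation invariant of $M$ is determined by $\pDR(M)$. For instance, the Chern classes modulo algebraic equivalence of a flat algebraic bundle depend only on its monodromy, however irregular the connection is at infinity (Corollary~\ref{C:chern}).

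The natural way to remove irregularity is to multiply the irregular values by $T$, keep the Stokes data fixed, and let $T$ tend to $0$. For $T\neq0$ this deformation goes back to Jimbo, Miwa and Ueno \cite{JMU}; for good meromorphic flat bundles in any dimension it was constructed by Mochizuki \cite{Mo1}. But $T=0$ is a critical point of the isomonodromy equations. Its analysis has been carried out for particular systems, beginning with Jimbo's work on the Painlev\'e equations \cite{Ji}, and coalescences of irregular values were studied, under conditions on the Stokes matrices, in \cite{CDG,Sa}. Mochizuki \cite{Mo2} has recently proved that holonomic modules with a given characteristic cycle form a bounded family. Boundedness alone does not provide a limit at $T=0$.

Two difficulties have to be overcome. The first is to show that a limit exists. This is done in Section~\ref{S:scale}, using metrics whose total curvature is bounded independently of $T$. The second is that the usual d\'evissage to meromorphic connections is not available in irregular families, since localization does not preserve relative coherence. We replace it by a twisted Radon transform, which encodes a holonomic module in a single connection over a function field (Section~\ref{S:radon}). We then show that relative holonomicity can be tested on that connection (Section~\ref{S:paths}). The transform is that of Brylinski \cite{Br} and D'Agnolo--Eastwood \cite{DE}. The idea of composing a Radon transform with a Veronese embedding is borrowed from Beilinson \cite{Be}.

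\section{Twisted modules, Radon transform and generic connections}\label{S:radon}
Until \S\ref{SS:main}, $X$ is projective and connected, of dimension $n\geq1$. We fix a closed conic Lagrangian subset $\Lambda\subset T^*X$, a very ample line bundle $\shl$, and a basis $y_0,\dots,y_N$ of $E^\vee:=\Gamma(X,\shl^4)$. These data are defined over a countable subfield $\Bbbk\subset\C$. Let $\PP$ and $\PP^\vee$ be the spaces of lines in $E$ and $E^\vee$. Then $X$ is embedded in $\PP$, with codimension at least $2$. On $\PP^\vee$ we use the affine chart $y_0=1$, and we write $\C(y)$ for the function field. We refer to \cite{Ka,Bj} for generalities on $\shd$-modules.

A \emph{twisted module} on $\PP$ is a coherent module over the differential operators acting on $\sho(1/2)$. By pulling back to $E\setminus\{0\}$ and taking sections, one identifies twisted modules with finitely generated modules over the Weyl algebra of $E$ on which the Euler field $\vartheta$ is diagonalizable with eigenvalues in $\frac12+\Z$. The Fourier transform preserves this condition, so it is an equivalence between twisted modules on $\PP$ and on $\PP^\vee$. Since $\sho(1/2)|_X=\shl^2$ is a true line bundle, Kashiwara's equivalence identifies coherent $\shd_X$-modules with twisted modules supported on $X$. We obtain a functor
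\[
\Phi:\{\text{coherent $\shd_X$-modules}\}\longrightarrow\{\text{twisted modules on }\PP^\vee\}.
\]
It is defined over any Noetherian $\Bbbk$-algebra of scalars, and has the following standard properties.
\begin{enumerate}
\item[$(\Phi1)$] $\Phi$ is exact and fully faithful, commutes with extension of scalars and preserves holonomicity. Its image is closed under subobjects and quotients.
\item[$(\Phi2)$] Outside the zero sections, the characteristic varieties of a twisted module and of its Fourier transform correspond under the Legendre transform.
\item[$(\Phi3)$] Let $M$ be holonomic, over $\C$. The de Rham complex of $\Phi M$ on $E^\vee$ is, up to shift, the Fourier--Sato transform of a complex $F^\circ$ which depends only on $F=\pDR(M)$. If $M$ is regular, so is $\Phi M$.
\end{enumerate}
For $(\Phi2)$, choose $\vartheta$-homogeneous generators. On each eigenspace of $\vartheta$ the two order filtrations then agree up to a shift, so the graded modules coincide.

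In $(\Phi3)$, $F^\circ$ is the pull-back of $F$ to the punctured cone over $X$, twisted by the sign local system of the double cover defined by $\shl^2$, and extended by zero. There is no contribution at the origin, because $\vartheta-\mu$ is invertible on convergent power series when $\mu\in\frac12+\Z$. We use here two known facts about the Fourier transform of monodromic modules: it commutes with the solution functor, with no regularity assumption, and it preserves regularity (\cite[\S7]{Br}, \cite[\S3]{HK}; see also \cite{Da}).

For a closed conic subset $W\subset T^*X$ we set
\[
W^\vee=\{y\in\PP^\vee\mid \text{there is $p\in X$ with $y(p)=0$ and $(p,dy(p))\in W$}\}.
\]
By $(\Phi2)$, the set $(\Char M)^\vee$ consists of the points above which $\Char\Phi M$ is not contained in the zero section. This also holds fibrewise over a ring of scalars.

Put $h=c_1(\shl)$. We shall use the fact that $\Omega^1_X\otimes\shl^2$ is globally generated. Products of $h$ and of Chern classes of its quotient bundles therefore have non-negative degree.

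\begin{lemma}\label{L:dom}
If $\dim W\leq n$, then $W^\vee$ is a proper closed subset of $\PP^\vee$. If $\dim W\geq n+1$, then $W^\vee=\PP^\vee$.
\end{lemma}
\begin{proof}
Sections of $\shl^4$ separate $1$-jets. The pairs $(p,y)$ occurring in the definition thus form a closed set of dimension at most $\dim W+N-n-1$. This gives the first assertion.

For the second, we may assume $W$ irreducible of dimension $n+1$. Let $\Gamma\subset\PP(T^*X)$ be its projectivization, which has dimension $n$, and let $\mathscr T\subset\Omega^1_X$ be the tautological line bundle on $\Gamma$. Each $y$ defines a section of the rank $n$ bundle $J=J^1(\shl^4)/(\mathscr T\otimes\shl^4)$ on $\Gamma$, and $y\in W^\vee$ if this section has a zero. The bundle $G=(\Omega^1_X/\mathscr T)\otimes\shl^2$ is globally generated, and
\[
c_n(J)=4h\sum_{i=0}^{n-1}c_i(G)(2h)^{n-1-i}.
\]
All terms have non-negative degree. Let $z\geq1$ be the dimension of the image of $\Gamma$ in $X$. The term $i=n-z$ is a positive multiple of the degree in $\PP^{n-1}$ of a general fibre of $\Gamma$ over this image. Hence $c_n(J)\neq0$, and every section of $J$ has a zero.
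\end{proof}

\begin{lemma}\label{L:rank}
Let $M\neq0$ be holonomic, over a field containing $\Bbbk$. Then $\Phi M$ has positive generic rank.
\end{lemma}
\begin{proof}
The module is defined over a finitely generated extension of $\Bbbk$, which embeds in $\C$ over $\Bbbk$. So we may work over $\C$. Let $y$ be general and let $X_y\subset X$ be its zero set. By $(\Phi3)$, the rank is, up to sign, the Euler characteristic of $R\Gamma_c(\{\re y\leq0\},F^\circ)$. Integrating first along the lines of the cone, we see that this equals $\pm\chi_c(X\setminus X_y,F)$.

By Kashiwara's index theorem, the stalkwise Euler characteristic of $F$ is the function $\sum_Z m_Z(-1)^{\dim Z}\Eu_Z$. Here the $m_Z\geq0$ are the multiplicities of the characteristic cycle, so they are not all zero. Let $\widetilde Z$ be the Nash blow-up of $Z$, let $\widetilde\Omega$ be its tautological cotangent bundle, and put $z=\dim Z$. MacPherson's formula \cite{Mac}, applied to $Z$ and to $Z\cap X_y$, gives
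\begin{align*}
(-1)^z\chi_c(Z\setminus X_y,\Eu_Z)&=\int_{\widetilde Z}c_z(\widetilde\Omega\otimes\shl^4)\\
&=\sum_i\int_{\widetilde Z}c_i(\widetilde\Omega\otimes\shl^2)(2h)^{z-i}\geq\int_Z(2h)^z>0.\qedhere
\end{align*}
\end{proof}

\begin{definition}
Let $K$ be a field containing $\Bbbk$. For a holonomic module $M$ on $X_K$, we denote by $V(M)$ the fibre of $\Phi M$ at the generic point. The twist is trivial on the chart $y_0=1$, so $V(M)$ is a finite-dimensional $K(y)$-vector space with a flat connection. A flat connection over $K(y)$ is \emph{admissible} if it is isomorphic to $V(M)$ for some $M$ with $\Char M\subset\Lambda_K$.
\end{definition}

\begin{proposition}\label{P:radon}
The following statements hold.
\begin{enumerate}
\item $\Phi M$ is the twisted minimal extension of $V(M)$. In particular it has no $\sho$-torsion, and $V(M)$ determines $M$.
\item Whether a connection is admissible depends only on the characteristic variety of its twisted minimal extension. Admissibility is preserved and reflected by field extensions.
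\item Let $M,M'$ be holonomic over $\C$, with characteristic varieties in $\Lambda$. Let $U$ be a dense Zariski open subset of $\{y_0=1\}\setminus\Lambda^\vee$. Then $\pDR(M)\simeq\pDR(M')$ if and only if the flat bundles $\Phi M|_U$ and $\Phi M'|_U$ have conjugate monodromies.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By $(\Phi1)$ and Lemma~\ref{L:rank}, every non-zero subobject or quotient of $\Phi M$ has full support.

(2) Let $\widetilde\Lambda$ be the inverse image of $\Lambda$ in $T^*\PP|_X$. We claim that $V$ is admissible if and only if the characteristic variety of its minimal extension lies in the union of the zero section and the Legendre transform of $\widetilde\Lambda$. Necessity follows from (1) and $(\Phi2)$.

Conversely, under this condition the inverse Fourier transform has characteristic variety in $\widetilde\Lambda\cup T^*_\PP\PP$, so it is a vector bundle on $\PP\setminus X$. Restrict it to a line disjoint from $X$. Any direct summand $\sho(d)$ would have the Atiyah class of $\sho(1/2)$, which is impossible. So the bundle is zero and the module is supported on $X$. This proves the claim. Finally, minimal extensions commute with field extensions.

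(3) By $(\Phi3)$ we may replace $M,M'$ by $M_\reg,M'_\reg$. The two flat bundles are then regular, hence determined by their monodromies, and we apply (1).
\end{proof}

\section{Paths of holonomic $\shd$-modules}\label{S:paths}
Let $R$ be the ring of germs of holomorphic functions along $[0,1]\subset\C$, and from now on let $K$ be its fraction field. Every non-zero element of $R$ is a polynomial times a unit. So $R$ is a principal ideal domain, and its maximal ideals are the points $s\in[0,1]$.

\begin{definition}\label{D:path}
A \emph{path of holonomic modules} on a smooth variety $X$ is a coherent $\shd_X\otimes_\C R$-module $\shm$ on $X_R$ which is flat over $R$, and whose characteristic variety lies in the product of a conic Lagrangian subset of $T^*X$ with $\Spec R$. Its fibres $\shm_s$, $s\in[0,1]$, are holonomic $\shd_X$-modules. The path is \emph{isomonodromic} if the perverse sheaves $\pDR(\shm_s)$ are all isomorphic.
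\end{definition}

\begin{remark}\label{R:an}
A presentation of $\shm$ involves finitely many elements of $R$. It therefore defines a coherent analytic $\DXS$-module, for a connected open neighbourhood $S$ of $[0,1]$. If $X$ is projective, then flatness and the bound on the characteristic variety hold on all of $X\times S$ after shrinking $S$. So a path gives a strict relative holonomic module in the sense of \cite{MS1,FM}.
\end{remark}

The next proposition shows that, in order to construct a path, it suffices to control one connection matrix at the generic point of $\PP^\vee$.

\begin{proposition}\label{P:path}
Let $q\in R[y]$ satisfy $q_s\neq0$ for every $s\in[0,1]$, and let $B$ be an $r\times r$ matrix of $1$-forms in $y$ with coefficients in $R[y]$. Assume that $(K(y)^r,d+B/q)$ is flat and admissible. Then there is a path $\shm$ such that $\Char\shm\subset\Lambda\times\Spec R$ and
\[
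V(\shm_s)\simeq(\C(y)^r,\,d+B_s/q_s)\qquad\text{for every }s\in[0,1].
\]
\end{proposition}
\begin{proof}
Write the given connection as $V(M_K)$, with $\Char M_K\subset\Lambda_K$. Choose a coherent $\shd_X\otimes R$-submodule $\shm'\subset M_K$ which spans $M_K$ over $K$, and set $\shn'=\Phi\shm'$.

Let $\eta_s$ be the generic point of the fibre of $\PP^\vee_R$ over $s$. Its local ring $\sho_s$ is a discrete valuation ring of $K(y)$. Since $q_s\neq0$, the lattice $\sho_s^r$ is stable under the connection. On the chart $y_0=1$, the module $\shn'$ is generated by finitely many vectors of $K(y)^r$ and their derivatives, and it spans $K(y)^r$. After multiplying $\shm'$ by an element of $K^*$, we can therefore find $c\in R\setminus\{0\}$ such that
\begin{equation}\label{E:lattice}
\sho_s^r\subset\shn'_{\eta_s}\subset c^{-1}\sho_s^r\qquad\text{for all }s.
\end{equation}

\subsubsection*{Step 1} We show that $\Char\shm'\subset\Lambda\times\Spec R$. Let $W_s\subset T^*X$ be the fibre of $\Char\shm'$ over $s$. By \eqref{E:lattice}, the stalk $\shn'_{\eta_s}$ is finitely generated over $\sho_s$. So $\Char\shn'$ lies in the zero section above $\eta_s$, and $(\Phi2)$ gives $W_s^\vee\neq\PP^\vee$. By Lemma~\ref{L:dom}, $\dim W_s\leq n$.

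It follows that a component of $\Char\shm'$ which lies over a closed point has codimension at least $n+1$ in $T^*X\times\Spec R$. The other components have codimension $n$ and lie in $\Lambda\times\Spec R$.

Over an affine open subset of $X$, every non-zero submodule of $\shm'$ remains non-zero over $K$, so its characteristic variety has codimension exactly $n$. Thus $\shm'$ is pure of grade $n$. By Gabber's purity theorem \cite[A.IV, Th.~4.11]{Bj}, all components of the characteristic variety of such a module have codimension $n$. Hence there is no component over a closed point.

\subsubsection*{Step 2} We correct the fibres. Let $\shn$ be the kernel of the morphism
\[
\shn'\longrightarrow\bigoplus_{c(s)=0}(\eta_s)_*\bigl(\shn'_{\eta_s}/\sho_s^r\bigr).
\]
It is a coherent twisted submodule, and its stalk at every $\eta_s$ is $\sho_s^r$. By $(\Phi1)$, $\shn=\Phi\shm$ for a coherent submodule $\shm\subset\shm'$. This submodule has no $R$-torsion, so it is a path by Step 1. Finally, $\Phi(\shm_s)=\shn_s$ has generic fibre $\sho_s^r\otimes_R\C_s$, with the connection $d+B_s/q_s$.
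\end{proof}

\section{Scaling the irregular values to zero}\label{S:scale}
Let $M\neq0$ be a holonomic $\shd_X$-module with $\Char M\subset\Lambda$. Choose a hypersurface $\Delta\subset\PP^\vee$ which contains $\Lambda^\vee$ and $\{y_0\cdots y_N=0\}$, and such that $\Phi M_\reg$ is a trivial algebraic bundle on $U=\PP^\vee\setminus\Delta$. We write
\[
V=\Phi M|_U,\qquad V_\reg=\Phi M_\reg|_U=(\sho_U^r,\,d+A_\reg).
\]
By Proposition~\ref{P:radon}(3), we may identify $V$ with $V_\reg$ as an analytic flat bundle.

\subsection{Reminder on the deformation of irregular values}
By the theorem of Kedlaya \cite{Ke} and Mochizuki \cite{Mo1}, there is a projective birational morphism $\pi:Y\to\PP^\vee$ with the following properties: $Y$ is smooth, $\pi$ is an isomorphism over $U$, the divisor $D=\pi^{-1}(\Delta)$ has normal crossings, and $V$ defines a good meromorphic flat bundle on $(Y,D)$.

Let $\HH=\{T\in\C\mid\re T>0\}$. The Stokes structure of $V$ extends uniquely to $Y\times\HH$ when each irregular value $a$ is replaced by $Ta$. This gives a good meromorphic flat bundle $\bV$ on $(Y\times\HH,D\times\HH)$ \cite[Ch.~4]{Mo1}. Let $\bE$ be its good Deligne--Malgrange lattice \cite[Ch.~2]{Mo1}, and let $V_T$, $E_T$ be the restrictions to $Y\times\{T\}$. We shall use the following properties.
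\begin{enumerate}
\item[(D1)] $V_1=V$. Parallel transport along $\HH$ identifies the local systems of all the $V_T$. For real $T>0$, the Stokes filtrations of $V_T$ are those of $V$, reindexed by $a\mapsto Ta$.
\item[(D2)] $\bE$ is locally free. Locally, after a ramification along $D$, it is contained in a lattice whose formal completion is a direct sum of logarithmic connections twisted by the $d(Ta)$. The eigenvalues of their residues lie in a fixed vertical strip.
\end{enumerate}
By GAGA, each $V_T$ is an algebraic flat bundle on $U$. By (D1), we may regard its sections as vectors of $r$ holomorphic functions on $U$, on which the connection acts as $d+A_\reg$.

\begin{lemma}\label{L:adm}
The generic fibre of $V_T$ is admissible for every $T\in\HH$.
\end{lemma}
\begin{proof}
On the chart $y_i\neq0$, the twisted minimal extension of $V_T$ is the ordinary minimal extension of $V_T\otimes(y_0/y_i)^{1/2}$. By Proposition~\ref{P:radon}(2), it suffices to show that the characteristic variety of the latter does not depend on $T$.

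The bundle $\bV'=\bV\otimes(y_0/y_i)^{1/2}$ is good. The characteristic variety of a good meromorphic flat bundle lies in the union of the conormal bundles to the strata of its polar divisor. (For a formal summand with irregular value $a$, the logarithmic vector fields which kill $a$ preserve a generating lattice and span the tangent space of the stratum.) This applies to $\bV'$, and also to the $\shd$-module $\bV'(!)$ dual to the dual flat bundle.

By Kashiwara's estimate for proper direct images, the direct images of these two modules on $\PP^\vee\times\HH$ have characteristic varieties in $T^*\PP^\vee\times T^*_\HH\HH$. So does
\[
\mathbf N=\operatorname{Im}\bigl(H^0(\pi\times\mathrm{id})_+\bV'(!)\to H^0(\pi\times\mathrm{id})_+\bV'\bigr).
\]
Being Lagrangian, $\Char\mathbf N$ has the form $\Lambda'\times T^*_\HH\HH$. The slices $T=\mathrm{const}$ are non-characteristic for all these modules. Restriction to a slice is thus exact, and commutes with duality and direct image. Hence $\mathbf N|_{\PP^\vee\times\{T\}}$ is the minimal extension in question, and its characteristic variety is $\Lambda'$.
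\end{proof}

\subsection{A uniform estimate on lines}
Fix a point $u\in U$. We call a line $C\subset\PP^\vee$ \emph{good} if it contains $u$ and meets $\Delta$ transversally, at smooth points above which $\pi$ is an isomorphism. Good lines form a non-empty Zariski open set among the lines through $u$. We regard them as curves in $Y$.

For a good line $C$, we remove sufficiently small open discs around the points of $C\cap\Delta$, and we denote by $\|\cdot\|_C$ the supremum norm on what remains. We set $E_T(k)=E_T\otimes\pi^*\sho(k)$, where $\sho(k)$ is trivialized on $U$ by $y_0^k$.

\begin{proposition}\label{P:line}
For every good line $C$ there is an integer $b\geq0$ with the following property. Let $k\geq0$, let $T_j\to0$ in $(0,1]$, and let $w_j\in\Gamma(C,E_{T_j}(k))$ be such that $\|w_j\|_C$ is bounded. Then a subsequence of $(w_j)$ converges locally uniformly on $C\cap U$. Any such limit is a vector of rational functions, with poles of order at most $b$ at finite distance and at most $k+b$ at infinity.
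\end{proposition}
\begin{proof}
Let $x$ be a coordinate at a point of $C\cap\Delta$, normalized so that the removed disc is $|x|<1$. It suffices to find a constant $c$, independent of $T\in(0,1]$, such that every section $w$ of $E_T$ on the closed disc satisfies
\begin{equation}\label{E:growth}
|w(x)|\leq c\,|x|^{-c}\exp\bigl(cT|x|^{-c}\bigr)\max_{|x'|=1}|w(x')|.
\end{equation}
Indeed, we can then apply Montel's theorem, and the exponential factor disappears in the limit. At infinity we apply \eqref{E:growth} to $x^kw_j$.

After a ramification, we may assume that the irregular values $a_1,\dots,a_r$ of $V|_C$, repeated with multiplicity, lie in $x^{-1}\C[x^{-1}]$. We use the coordinate $-\log x=t+\sqrt{-1}\,\theta$, $t\geq0$. Unless otherwise stated, implied constants are independent of $T$ and $w$.

\subsubsection*{Step 1: transition matrices}
Cover the punctured disc by the interiors of small closed sectors $\Omega_1,\dots,\Omega_p$, in cyclic order. We choose them so that only consecutive sectors meet, and so that the overlaps contain no Stokes direction. On $\Omega_\alpha$ take a flat basis $(v^\alpha_i)$ adapted to the Stokes filtration of $V$, with $v_i^\alpha$ of exponential size $e^{-a_i}$. Write
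\[
w=\sum_i g_i^\alpha\,e^{Ta_i}v_i^\alpha .
\]
By (D1), the basis $(v_i^\alpha)$ is also adapted to the Stokes filtration of $V_T$. Thus (D2) and the Hukuhara--Turrittin theorem give
\begin{equation}\label{E:apriori}
|g^\alpha|\leq c_{w,T}\,e^{\nu t},
\end{equation}
where the exponent $\nu$ is independent of $w$ and $T$. The constant $c_{w,T}$ is not controlled.

On overlaps we have $g^{\alpha+1}=G^\alpha g^\alpha$, where $G^\alpha_{ij}=S^\alpha_{ij}e^{T(a_j-a_i)}$ and $S^\alpha$ is a constant invertible block triangular matrix. Suppose that $S^\alpha_{ij}\neq0$ and that $a_j-a_i$ has a pole of order $m\geq1$. Put $t_m=m^{-1}\log(1/T)$. If the disc is small enough, then for some fixed $\varepsilon>0$ we have on the overlap
\[
T(a_j-a_i)=O(e^{m(t-t_m)}),\qquad \re T(a_j-a_i)\leq-\varepsilon e^{m(t-t_m)} .
\]
In particular $G^\alpha$ is bounded. So is its inverse, because $\det G^\alpha=\det S^\alpha$.

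Let $\mathcal T$ be the set consisting of $0$ and the numbers $t_m$; its cardinality is bounded. Let $d(t)$ be the distance from $t$ to $\mathcal T$. Then $e^{T(a_j-a_i)}$ equals $1+O(e^{-d(t)})$ for $t\leq t_m$, and $O(e^{-d(t)})$ for $t\geq t_m$. Hence, on each component $J$ of $[0,\infty)\setminus\mathcal T$,
\begin{equation}\label{E:neck}
G^\alpha=G^\alpha_J+O(e^{-d(t)}).
\end{equation}
Here $G_J^\alpha$ is obtained from $S^\alpha$ by deleting some entries outside the diagonal blocks. It is therefore invertible, and it belongs to a finite set independent of $T$. These bounds hold on slightly larger sectors, so by Cauchy's inequalities they may be differentiated in $(t,\theta)$.

\subsubsection*{Step 2: a metric with bounded total curvature}
Let $\sigma$ be the convolution of $d/r$ with a fixed non-negative mollifier. Then $\sigma\geq0$, $\sigma=d/r+O(1)$, and the derivatives of $\sigma$ are bounded. Since $\mathcal T$ has bounded cardinality,
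\[
\kappa:=|\sigma''|+e^{-\sigma}\qquad\text{satisfies}\qquad\int_0^\infty\kappa\,dt=O(1).
\]
We construct a Hermitian metric $\mathsf h$ over the punctured disc, whose curvature in the coordinates $(t,\theta)$ is $O(\kappa(t))$, and which satisfies
\begin{equation}\label{E:compare}
|g^\alpha|=O(|w|_{\mathsf h}),\qquad |w|_{\mathsf h}=O(e^t|g^\alpha|).
\end{equation}

Fix a component $J$. Make constant linear changes of the vectors $g^\alpha$, chosen in a finite set, so that $G^\alpha_J=1$ for $\alpha<p$ and $G^p_J$ is upper triangular. Let $\lambda_1,\dots,\lambda_r$ be the diagonal entries of $G_J^p$, and put $\mu_i=(2\pi)^{-1}\log|\lambda_i|$. Determine $\theta$ continuously from $\Omega_1$ to $\Omega_p$, so that on the last overlap its value on $\Omega_p$ exceeds its value on $\Omega_1$ by $2\pi$. On $\Omega_\alpha$ consider the metric
\[
|w|^2_\alpha=\sum_{i=1}^re^{2\mu_i\theta+2i\sigma(t)}|g_i^\alpha|^2 .
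\]
Its curvature is $O(|\sigma''|)$. In the obvious orthonormal frame, its Chern connection has bounded coefficients with bounded derivatives.

The transition matrix between two such orthonormal frames is a constant unitary matrix plus a term which is $O(e^{-\sigma})$ in $C^2$-norm. Indeed, the diagonal of $G_J^\alpha$ becomes unitary, by the choice of the $\mu_i$. Its entry of index $(i,j)$, $i<j$, is multiplied by $O(e^{(i-j)\sigma})$. The error in \eqref{E:neck} becomes $O(e^{-d+(r-1)\sigma})=O(e^{-\sigma})$. The determinant has modulus $1$, so the inverse is bounded too. Patching the metrics $|\cdot|_\alpha$ by a fixed partition of unity in $\theta$ thus gives a metric $\mathsf h_J$ with curvature $O(\kappa)$. It satisfies \eqref{E:compare}, because $r\sigma\leq t+O(1)$.

Patching the original metrics $|g^\alpha|^2$ gives another metric $\mathsf h_0$. Where $d\leq2$, the matrices of $\mathsf h_0$, of $\mathsf h_J$ and of their inverses are bounded in $C^2$-norm, and $\kappa$ is bounded below. We define $\mathsf h$ to be $\mathsf h_0$ where $d\leq1$ and $\mathsf h_J$ where $d\geq2$, and we interpolate in between by a cut-off function with bounded derivatives. This metric has the required properties.

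\subsubsection*{Step 3: convexity}
Assume $w\neq0$. Since $w$ is holomorphic, the Laplacian of $\log|w|_{\mathsf h}$ is at least $-c_1\kappa$, for a uniform constant $c_1$. Define $\varphi$ by $\varphi''=c_1\kappa$ and $\varphi(0)=\varphi'(0)=0$. Then $0\leq\varphi(t)\leq c_2t$, with $c_2$ uniform. The function $\log|w|_{\mathsf h}+\varphi(t)$ is subharmonic, so
\[
\psi(t)=\max_\theta\log|w|_{\mathsf h}+\varphi(t)
\]
is convex. By \eqref{E:apriori} and \eqref{E:compare}, its slope at infinity is at most $c_3=\nu+1+c_2$. Therefore $\psi(t)\leq\psi(0)+c_3t$ for all $t\geq0$, an inequality in which $c_{w,T}$ no longer appears. By \eqref{E:compare},
\[
|g^\alpha|=O\bigl(|x|^{-c_3}\max_{|x'|=1}|w(x')|\bigr).
\]
The $v_i^\alpha$ have moderate growth in the frame of $V_\reg$, because $V_\reg$ is regular. This proves \eqref{E:growth}.
\end{proof}

\subsection{Convergence of frames}
Put $\bE(k)=\bE\otimes\pi^*\sho(k)$. Its direct image on $\HH$ is coherent and torsion-free, hence free. Let $\mathbf w_1,\dots,\mathbf w_\ell$ be a basis. Since $\bE$ is locally free, the restrictions $\mathbf w_i(T)$ are linearly independent for every $T$. We denote their span by $W_T\subset\Gamma(Y,E_T(k))$.

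The sheaf $(\pi\times\mathrm{id})_*\bE$ has rank $r$ and is flat over $\HH$. Serre's theorems, applied to it near $T=1$, show that for large $k$ the space $W_1$ spans the generic fibre of $V$, and that
\begin{equation}\label{E:hilbert}
\ell=rk^N/N!+O(k^{N-1}).
\end{equation}
We view an $r$-tuple of elements of $W_T$ as an $r\times r$ matrix of holomorphic functions on $U$.

\begin{proposition}\label{P:frames}
For $k$ large, there are a sequence $T_j\to0$ in $(0,1]$, tuples $e_j\in W_{T_j}^r$, and a matrix $e\in GL_r(\C(y))$ with entries regular at $u$, such that each Taylor coefficient of $e_j$ at $u$ converges to the corresponding coefficient of $e$.
\end{proposition}
\begin{proof}
There are only countably many possible values of $b$ in Proposition~\ref{P:line}. So one value is valid for a set $\mathscr C$ of good lines which is not contained in a countable union of proper algebraic subsets. Let $\delta$ be an equation of $\Delta$ in the chart $y_0=1$, and set $k'=k+b(1+\deg\delta)$. If $w$ is a limit on $C\in\mathscr C$ as in Proposition~\ref{P:line}, then $\delta^bw$ is polynomial of degree at most $k'$.

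Let $P_{k'}$ be the space of polynomials of degree at most $k'$. Define $\tau:W_T\to P_{k'}^r$ by sending $w$ to the Taylor polynomial of degree $k'$ of $\delta^bw$ at $u$. Fix any sequence $T_j\to0$ in $(0,1]$. We claim:
\[
(*)\qquad\text{if $w_j\in W_{T_j}$ and $\tau(w_j)$ is bounded, then $\|w_j\|_C$ is bounded for each $C\in\mathscr C$.}
\]
Otherwise $\|w_j\|_C\to\infty$ along a subsequence, and $w_j/\|w_j\|_C$ has a limit $w$ of norm $1$. Then $\delta^bw$ is a non-zero polynomial vector of degree at most $k'$ which vanishes to order $k'+1$ at $u$. This is absurd.

We draw two consequences. First, $\tau$ is injective on $W_{T_j}$ for large $j$. If not, take non-zero elements $w_j$ of the kernels, along a subsequence. Some $C\in\mathscr C$ is contained in the zero set of none of them. Multiplying the $w_j$ by large scalars then contradicts $(*)$.

Second, if $\tau(w_j)$ is bounded, then every homogeneous term of degree $>k'$ in the Taylor series of $\delta^bw_j$ tends to $0$. By $(*)$ and Proposition~\ref{P:line}, this holds after restriction to each line of $\mathscr C$. Since $\mathscr C$ is Zariski dense, finitely many such restrictions determine a homogeneous polynomial of a given degree.

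Passing to a subsequence, we may assume that $\tau(W_{T_j})$ converges in the Grassmannian to a subspace $W\subset P_{k'}^r$ of dimension $\ell$. Suppose that $W$ does not span $\C(y)^r$. Then its projection to some $r-1$ coordinates is injective, so $\ell\leq(r-1)\binom{k'+N}{N}$. As $k'-k$ does not depend on $k$, this contradicts \eqref{E:hilbert} for large $k$.

We can thus choose $Q\in W^r$ with $\det Q\neq0$, and $e_j\in W_{T_j}^r$ with $\tau(e_j)\to Q$. The matrix $e=\delta^{-b}Q$ has the required property.
\end{proof}

\section{Deformation to $M_\reg$ and the fibres of $\pDR$}
\subsection{A space of connection matrices}
We keep the notation of Section~\ref{S:scale}, with $k$ large. Let $Z$ be the set of pairs $(T,f)$, where $T\in\HH$ and $f\in W_T^r$ is a basis of the generic fibre of $V_T$. Through the $\mathbf w_i$, it is the complement of a proper analytic subset of $\HH\times\C^{\ell r}$. So $Z$ is a connected complex manifold, and it contains a point with $T=1$.

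The connection matrices $A$ of the $V_T$ in these bases have bounded degree. Indeed, $Y$ is rational and $\HH$ is Stein and contractible, so $\det\bE(k)$ is the pull-back of a line bundle $\mathscr B$ on $Y$. The connection on $\bE(k)$ has poles of some bounded order $m$. By Cramer's rule,
\[
\det f\in\Gamma(Y,\mathscr B),\qquad (\det f)\,A_{ij}\in\Gamma(Y,\mathscr B\otimes\Omega^1_Y(mD)),
\]
and these sections depend holomorphically on $(T,f)$. Multiplying by a suitable fixed rational section of $\mathscr B^{-1}$, we get $A=B/q$. Here $q$ is a polynomial and $B$ is a matrix of polynomial $1$-forms, and their degrees are bounded independently of $(T,f)$.

In the projective space of pairs $[q:B]$ with this bound on degrees, let $\mathscr A$ be the open subset where $q$ is not the zero polynomial. We have obtained a holomorphic map $\beta:Z\to\mathscr A$. Let $\Sigma$ be the smallest closed analytic subset of $\mathscr A$ containing $\beta(Z)$. It is irreducible, because $Z$ is a connected manifold. Each point $\xi=[q:B]$ of $\Sigma$ defines a flat connection $V^\xi=(\C(y)^r,d+B/q)$.

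\begin{lemma}\label{L:ends}
There are points $\xi_0,\xi_1\in\Sigma$ such that $V^{\xi_0}\simeq V(M_\reg)$ and $V^{\xi_1}\simeq V(M)$.
\end{lemma}
\begin{proof}
Let $\xi_1$ be the image of a point of $Z$ with $T=1$. Take $T_j$, $e_j$ and $e$ as in Proposition~\ref{P:frames}. For large $j$ we have $\det e_j\neq0$, so $(T_j,e_j)\in Z$. Write $\beta(T_j,e_j)=[q_j:B_j]$, with $(q_j,B_j)$ of norm $1$. Then
\[
q_j\,(de_j+A_\reg e_j)=e_jB_j .
\]
Along a subsequence, $(q_j,B_j)$ tends to some $(q,B)\neq0$. Passing to the limit in the Taylor series at $u$, we find $q\,(de+A_\reg e)=eB$. Since $\det e\neq0$, the vanishing of $q$ would imply that of $B$. So $q\neq0$, and $\xi_0=[q:B]$ lies in $\Sigma$. The matrix $e$ is an isomorphism from $V^{\xi_0}$ to $V(M_\reg)$.
\end{proof}

\subsection{Main results and proofs}\label{SS:main}
We now allow $X$ to be any smooth quasi-projective variety.

When $X$ is projective, we define \emph{deformation equivalence} on both sides, using connected Riemann surfaces $S$ as parameter spaces. For holonomic modules, it is the equivalence relation generated by being two fibres of a strict holonomic $\DXS$-module. For perverse sheaves, it is generated by being two fibres of a torsion-free perverse complex on $X\times S$ in the sense of \cite[\S3]{FM}, that is, of a perverse $S$-$\C$-constructible complex all of whose derived fibres are perverse.

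\begin{theorem}\label{T:main}
Let $M$ be a holonomic module on a smooth complex quasi-projective variety $X$. There is a path of holonomic modules $\shm$, with characteristic variety in $\Char(M)\times\Spec R$, such that
\[
\shm_1\simeq M,\qquad\shm_0\simeq M_\reg,\qquad\pDR(\shm_s)\simeq\pDR(M)\quad\text{for all }s\in[0,1].
\]
\end{theorem}

\begin{theorem}\label{T:class}
Let $M$ and $M'$ be holonomic $\shd_X$-modules.
\begin{enumerate}
\item $\pDR(M)\simeq\pDR(M')$ if and only if $M$ and $M'$ are joined by a finite chain of isomonodromic paths. Two paths always suffice.
\item If $X$ is projective, $M$ and $M'$ are deformation equivalent if and only if $\pDR(M)$ and $\pDR(M')$ are. Thus $\pDR$ induces a bijection on deformation classes.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The module $M$ extends to a holonomic module on a smooth projective compactification, and the conclusion restricts to open subsets. So we may assume that $X$ is projective and connected of dimension $n\geq1$, and that $M\neq0$. We apply the preceding constructions with $\Lambda=\Char M$.

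Let $\widetilde\Sigma\to\Sigma$ be a resolution of singularities. The manifold $\widetilde\Sigma$ is connected, and it remains so when a proper analytic subset is removed. Hence finitely many points of $\Sigma$ outside a proper analytic subset can be joined by a real analytic arc $[0,1]\to\Sigma$ which avoids this subset.

\subsubsection*{Step 1: arcs give paths}
There are countably many homogeneous polynomials with coefficients in $\Bbbk$. So we can choose $\xi_*\in\beta(Z)$ such that each of them which vanishes at $\xi_*$ vanishes on $\beta(Z)$, and hence on $\Sigma$.

Let $\gamma:[0,1]\to\Sigma$ be a real analytic arc through $\xi_*$. It is given by a pair $(q,B)$ with coefficients in $R$, and $q_s\neq0$ for all $s$. The $K$-point $[q:B]$ and the $\C$-point $\xi_*$ satisfy the same homogeneous equations over $\Bbbk$. Therefore $(K(y)^r,d+B/q)$ and $V^{\xi_*}$ are obtained by extension of scalars from a single connection, defined over a finitely generated extension of $\Bbbk$.

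By Lemma~\ref{L:adm}, $V^{\xi_*}$ is admissible. By Proposition~\ref{P:radon}(2), so is the connection over $K(y)$. Proposition~\ref{P:path} now gives a path $\shm^\gamma$, with characteristic variety in $\Lambda\times\Spec R$, such that
\begin{equation}\label{E:arc}
V(\shm^\gamma_s)\simeq V^{\gamma(s)}\qquad\text{for all }s\in[0,1].
\end{equation}

\subsubsection*{Step 2: the monodromy along $\Sigma$}
Every $\xi\in\Sigma$ lies on such an arc, so $V^\xi$ is admissible. In particular it extends to a flat bundle on $U$, and defines a representation $\rho_\xi$ of $\pi_1(U)$, up to conjugacy.

Given $\xi=[q:B]$, choose a base point and loops in $U\cap\{q\neq0\}$ which generate $\pi_1(U)$. The same loops compute $\rho_{\xi'}$ for $\xi'$ near $\xi$. Locally on $\Sigma$, the representation $\rho_\xi$ is therefore given by holomorphic matrices.

Let $\mathscr K$ be the conjugacy class of the monodromy of $V$. Its closure $\overline{\mathscr K}$ and its boundary $\overline{\mathscr K}\setminus\mathscr K$ are closed algebraic sets, invariant under conjugation. The set of $\xi$ with $\rho_\xi\in\overline{\mathscr K}$ is closed analytic, and contains $\beta(Z)$ by (D1). So it is all of $\Sigma$. Consequently
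\[
\Sigma'=\{\xi\in\Sigma\mid\rho_\xi\notin\mathscr K\}
\]
is a closed analytic subset. It contains none of the points $\xi_0$, $\xi_*$, $\xi_1$.

\subsubsection*{Step 3: conclusion}
Choose an arc $\gamma$ in $\Sigma\setminus\Sigma'$ which goes from $\xi_0$ to $\xi_1$ and passes through $\xi_*$. Set $\shm=\shm^\gamma$. By \eqref{E:arc}, Lemma~\ref{L:ends} and Proposition~\ref{P:radon}(1), we have $\shm_0\simeq M_\reg$ and $\shm_1\simeq M$. For every $s$, the monodromy of $\Phi\shm_s|_U$ lies in $\mathscr K$. Hence $\pDR(\shm_s)\simeq\pDR(M)$, by Proposition~\ref{P:radon}(3).
\end{proof}

\begin{corollary}\label{C:chern}
Let $(G,\nabla)$ and $(G',\nabla')$ be flat algebraic bundles on $X$ with conjugate monodromies, and with arbitrary singularities at infinity. Then $G$ and $G'$ are joined by a chain of algebraic families of vector bundles over irreducible bases. In particular their Chern classes in the integral Chow groups of $X$ are algebraically equivalent.
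\end{corollary}
\begin{proof}
We may assume that $\nabla'$ is regular. The path given by Theorem~\ref{T:main} has characteristic variety in the zero section, so it is $\sho$-coherent. It is flat over $R$ and its fibres are locally free, so it is a vector bundle on $X_R$. It descends to a finitely generated $\C$-subalgebra of $R$, whose spectrum is an irreducible variety. The bundles $G$ and $G'$ are two fibres of this family.
\end{proof}

\begin{example}
On the affine line, let $\shm$ be defined by the equation $(x\partial_xx+s)\,v=0$. For $s\neq0$, the fibre $\shm_s$ is the simple irregular module generated by $x^{-1}e^{s/x}$. The fibre $\shm_0$ is regular, of length three.

For every $s$, the monodromy is trivial, and the nearby and vanishing cycles at $0$ have dimensions $1$ and $2$. Neither the equation nor its adjoint has a non-zero holomorphic solution at $0$. So the canonical map is injective, the variation is surjective, and their composite on nearby cycles is zero. These conditions determine the perverse sheaf, and $\shm$ is an isomonodromic path as in Theorem~\ref{T:main}.

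The equation $(x^2\partial_x+s)\,v=0$ defines the same modules for $s\neq0$, but for $s=0$ it has the holomorphic solution $1$. Its limit is therefore not $M_\reg$. This shows why the fibres have to be corrected in Step 2 of Proposition~\ref{P:path}.
\end{example}

\begin{proof}[Proof of Theorem~\ref{T:class}]
(1) If $\pDR(M)\simeq\pDR(M')$, then $M_\reg\simeq M'_\reg$, and we apply Theorem~\ref{T:main} to $M$ and to $M'$. The converse holds by definition.

(2) Let $\shm$ be a strict holonomic $\DXS$-module. Its relative de Rham complex is perverse \cite[Th.~4.1]{FM}, and its derived fibres are the perverse sheaves $\pDR(\shm_s)$. So $\pDR$ preserves deformation equivalence.

Conversely, let $\shf$ be a torsion-free perverse complex on $X\times S$. Its dual is again torsion-free perverse \cite[\S3]{FM}. The relative Riemann--Hilbert functor sends this dual to a strict regular holonomic module, and commutes with restriction to fibres \cite[Cor.~4 and Prop.~3.25]{MS2}. We obtain a strict family of regular modules whose de Rham complexes are the fibres of $\shf$.

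Hence, if $\pDR(M)$ and $\pDR(M')$ are deformation equivalent, so are $M_\reg$ and $M'_\reg$. By Theorem~\ref{T:main} and Remark~\ref{R:an}, so are $M$ and $M'$. Surjectivity on classes follows from the regular Riemann--Hilbert correspondence.
\end{proof}

\begin{remark}
The path of Theorem~\ref{T:main} is not canonical. The proof uses the algebraicity of $X$ in the Radon transform and in \eqref{E:hilbert}; it does not treat holonomic modules on arbitrary complex manifolds.
\end{remark}

\end{document}
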